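\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\Aut}{\mathop{\mathrm{Aut}}\nolimits}
\newcommand{\meas}{\mathop{\mathrm{meas}}\nolimits}
\newcommand{\defi}[1]{\emph{#1}}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

{\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
}
{\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
}

\begin{document}

\title{Plane curves with many integral points}
\author{Claude}
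\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\CC$ be an irreducible plane curve of degree $d\ge 2$.
If $\CC$ has more than $cB^{1/d-\delta}$ integral points with coordinates
bounded by $B$, then $\CC$ is parametrised by polynomials. Here $c$ and
$\delta>0$ depend only on $d$.
We deduce the sharp form of the Bombieri--Pila theorem: the largest number
of such points on a curve of degree $d$ is $c_dB^{1/d}+O_d(1)$, for an
explicit constant $c_d\sim 4d/e$.
We also prove the bound $O_\epsilon(d^{4+\epsilon}B^{1/d})$ for all $d$ and $B$.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $P\in\Qq[x,y]$ be a polynomial of degree $d\ge2$, irreducible over $\Cc$.
We call $\CC=(P(x,y)=0)$ an \defi{irreducible curve} of degree $d$.
For $B\ge2$ we denote by $N(\CC,B)$ the number of points of
$\CC\cap\Zz^2$ in the square $[-B,B]^2$.
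The basic uniform estimate is the following \cite{BP}:

\begin{theorem*}[Bombieri--Pila theorem]
For every $\epsilon>0$ we have $N(\CC,B)\le c(d,\epsilon)\,B^{\frac1d+\epsilon}$.
\end{theorem*}

The exponent $\frac1d$ is reached by $(y=x^d)$. This is a
\defi{polynomial curve}: it is rational with only one place at infinity, or
equivalently it has a parametrisation by polynomials.
Our first result is that the exponent can be lowered, uniformly, for all
other curves.

\begin{theorem}
\label{th:inverse}
For each $d\ge2$ there exist $\delta>0$ and $c>0$ with the following
property. If an irreducible curve $\CC$ of degree $d$ is not a polynomial
curve, then for all $B\ge2$
$$N(\CC,B)\le c\,B^{\frac1d-\delta}.$$
\end{theorem}

For one fixed curve Siegel's theorem gives much more, but here the
coefficients may grow with $B$.
The main case is that of positive genus. It answers a question stated by
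Mendes da Costa \cite[Question~1]{Me}, who treated the curves $y^2=f(x)$
with $f$ a monic cubic, building on the work of Helfgott and Venkatesh \cite{HV}.
For rational points on projective curves the corresponding improvement of
Heath-Brown's exponent $\frac2d$ \cite{Hb} is due to Ellenberg and
Venkatesh \cite{EV}. Their proof uses that the determinant method saves a
power of the height of the curve. For integral points it only saves a power
of the height of the leading form of $P$, and their argument does not apply.

For example, suppose that the leading form of $P$ is positive definite.
Then the curve $(P=k)$ has at least two points at infinity. So if $k\ge1$
and $P-k$ is irreducible, the equation $P(x,y)=k$ has
$O_P(k^{1/d^2-\delta/d})$ integral solutions.

Bodin \cite{Bo} proved that if an irreducible generic fiber of a polynomial
has infinitely many integral points, then the polynomial is algebraically
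equivalent to $x$ or to a quadratic polynomial of Pell type.
Theorem~\ref{th:inverse} shows that the first case can be recognised in a
single square.

\begin{corollary}
\label{cor:coord}
Let $P\in\Qq[x,y]$ have degree $d\ge2$. Let $k\in\Qq$ be such that $P-k$ is
irreducible and $\CC=(P(x,y)=k)$ is non-singular.
If $N(\CC,B)>c\,B^{\frac1d-\delta}$ for one value of $B\ge2$, then
$P\circ\Phi(x,y)=x$ for some algebraic automorphism $\Phi\in\Aut\Qq^2$.
\end{corollary}

A conjecture of Schmidt \cite{Sc} predicts $N(\CC,B)\le c(d,\epsilon)B^\epsilon$
in positive genus. We do not reach this. Our $\delta$ is small, and we have
not computed it.

\bigskip
\bigskip

We will use Theorem \ref{th:inverse} to find what should replace the factor
$c(d,\epsilon)B^\epsilon$ in the Bombieri--Pila theorem.
Pila \cite{Pi} replaced it by $c(d)(\log B)^{2d+3}$, and Walkowiak \cite{Wa}
by $2^{48}d^8(\log B)^5$.
The best previous factors are $c\,d^2(\log B)^{O(1)}$, due to Binyamini,
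Cluckers and Novikov \cite{BCN}, and the following one
\cite[Theorem~3]{CCDN}:

\begin{theorem*}[Castryck--Cluckers--Dittmann--Nguyen]
There is an absolute constant $c$ such that for every irreducible curve of
degree $d$
$$N(\CC,B)\le c\,d^3(\log B+d)\,B^{\frac1d}.$$
\end{theorem*}

For a polynomial curve, \cite{Bo} gives a bound without logarithm, but its
leading constant and its range of validity depend on the curve.
We determine the maximum over all curves, up to a bounded error.
For a monic polynomial $f\in\Zz[t]$ of degree $d$ and an integer $b\ge1$, set
$$\nu(f,b)=\frac{\#\{t\in\Zz/b\Zz\mid f(t)=0\}}{b^{1-\frac1d}},
\qquad \kappa_d=\sup_{f,b}\,\nu(f,b).$$
We will see that $\kappa_d$ is a finite product of local factors.

\begin{theorem}
\label{th:sharp}
Let $d\ge2$ and $c_d=2^{2-\frac1d}\kappa_d$. Then
$$\max_{\CC}\,N(\CC,B)=c_d\,B^{\frac1d}+O_d(1),$$
where $\CC$ runs over all irreducible curves of degree $d$.
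\end{theorem}

For instance $c_2=8/\sqrt3$, see Example \ref{ex:conic}.
Konyagin \cite{Ko} proved that $\kappa_d\le d/e+O(\log^2d)$. With
Example~\ref{ex:binom} this gives
$$c_d=\frac{4d}{e}+O(\log^2d).$$

The error term in Theorem \ref{th:sharp} is large when $d$ is large.
Our last result removes the logarithm while keeping a polynomial dependence
on the degree.

\begin{theorem}
\label{th:degree}
For every $\epsilon>0$ there exists $c(\epsilon)$ such that for all
$d\ge2$, all irreducible curves $\CC$ of degree $d$ and all $B\ge2$
$$N(\CC,B)\le c(\epsilon)\,d^{4+\epsilon}B^{\frac1d}.$$
\end{theorem}

This is the counterpart for integral points of the bound $c(d)B^{2/d}$ of
Walsh \cite{Wl} for rational points, and of its refinement $c\,d^4B^{2/d}$
in \cite{CCDN}.

\bigskip
\bigskip

In place of interpolation determinants we use the Hodge index theorem on an
arithmetic surface, in the spirit of Mumford's gap principle \cite{Mu}.
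It gives an inequality of the type of Gallagher's larger sieve \cite{Ga},
whose main term is exactly $\frac1d\log(B+1)$. The height of the curve
appears only in the diagonal terms.
We then weight the pairs of points by a positive semi-definite matrix, as
in the bounds for spherical codes \cite{Si,KL}. The weight comes from the
Mordell--Weil group for Theorem~\ref{th:inverse}, and from the reducible
fibers for Theorem~\ref{th:degree}.
The idea of combining a prime slightly below the critical size with sphere
packing in the Mordell--Weil lattice is due to Helfgott and Venkatesh \cite{HV}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Non-polynomial curves}
\label{sec:inverse}

The letter $\ell$ always denotes a prime. In Sections \ref{sec:inverse} and
\ref{sec:poly} implied constants depend only on $d$, and on $\epsilon$ when it appears.
We denote by $X$ the smooth projective model of $\CC$ over $\Qq$, by $g$ its
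genus and by $J$ its Jacobian.

\subsection{Size of the coefficients}

We may suppose that $P$ has coprime integral coefficients and that
$N(\CC,B)>d^2$. Let $H$ be the largest absolute value of a coefficient.
We bound $H$ as in \cite{Hb}. By B\'ezout's theorem, a polynomial of degree
at most $d$ that vanishes at $d^2+1$ points of $\CC$ is proportional to $P$.
So Cramer's rule gives
$$H\le\big((d+1)^2B^d\big)^{(d+1)^2}.$$

An integral point of $\CC$ in $[-B,B]^2$ is \defi{ordinary} if
$P_y=\partial P/\partial y$ does not vanish at it.
At most $d(d-1)$ points are not ordinary, so at least three are ordinary. Set
$$M=(d+1)^2H(B+1)^d,\qquad \Lambda=\log(4M^3),\qquad \beta=\frac1d\log(B+1).$$
For $(x_0,y_0)$ in the square, the absolute values of the coefficients of
$P(x_0+s,y_0+t)$ have sum at most $M$. With an absolute constant $c$ we have
\begin{equation}
\label{eq:Lambda}
\Lambda\le c\,d^4\log B.
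\end{equation}

\subsection{Case of $\CC$ being rational}

\begin{lemma}
\label{lem:rational}
Suppose that $g=0$.
\begin{enumerate}
\item \label{it:r1} If $\CC$ has one place at infinity, it has a birational
parametrisation by $p(t),q(t)\in\Qq[t]$ with $\max(\deg p,\deg q)=d$, whose
coefficients have numerators and denominators bounded by $B^{O(1)}$.
\item \label{it:r2} Otherwise $N(\CC,B)\ll B^\epsilon$ for every $\epsilon>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose three ordinary points. There is a unique birational parametrisation
$(U/W,V/W)$ of $\CC$ that sends $0,1,\infty$ to these points. Here $U,V,W$
are forms of degree $d$ in $(s,t)$ without common zero, defined up to a
common scalar.
The map that sends $P$ and the three points to $(U:V:W)\in\Pp^{3d+2}$ has a
constructible graph defined over $\Qq$. In characteristic zero such a map is
given piecewise by finitely many rational maps over $\Qq$. Hence we can take
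$U,V,W$ with integral coefficients bounded by $B^{O(1)}$.

The places at infinity are the zeros of $W$. If there is only one, then $W$
is a multiple of a power of a rational linear form, and a linear change of
parameters gives (\ref{it:r1}).

Suppose now that $W$ has at least two zeros. Choose $j\in\{0,\ldots,d\}$
such that $U+jV$ and $W$ have a resultant $R\neq0$. Then $|R|\le B^{O(1)}$.
The forms $Rs^{2d-1}$ and $Rt^{2d-1}$ are combinations of $U+jV$ and $W$,
whose multipliers are integral forms of degree $d-1$ with coefficients
bounded by $B^{O(1)}$.
An ordinary point $(x,y)$ comes from coprime integers $(s,t)$, at which
$U=xW$ and $V=yW$. It follows that
$$W(s,t)\text{ divides }R,\qquad |s|,|t|\le B^{O(1)}.$$

If $W$ splits over $\Qq$, then $(s,t)$ is determined by the values of two
non-proportional linear factors. These values divide $R$, which has
$O(B^\epsilon)$ divisors.

Otherwise $W$ has a primitive irreducible factor $as^m+\cdots$ of degree
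$m\ge2$, with a root $(\theta:1)$. The algebraic integer
$\alpha=a(s-\theta t)$ determines $(s,t)$ and divides $a^{m-1}R$. So there
are $O(B^\epsilon)$ possibilities for the ideal $(\alpha)$ of $\Qq(\theta)$.
The vector formed by the $\log|\alpha'|$, for $\alpha'$ conjugate to
$\alpha$, lies in a cube of side $O(\log B)$.
If two numbers $\alpha$ generate the same ideal and their vectors lie in
the same unit cube, their quotient is an algebraic integer of degree at most
$d$ with all conjugates bounded by $e$. There are $O(1)$ such integers.
So each ideal gives $O((\log B)^m)$ points, which proves (\ref{it:r2}).
\end{proof}

\subsection{Hodge index theorem}

We use Zhang's intersection pairing of integrable adelic divisors on $X$
\cite{Z2}, extended to real linear combinations.
Such a divisor $\bar D$ consists of a divisor $D$ and of a Green function
$g_v=-\log\|1_D\|_v$ at each place $v$, with curvature measure $c_1(\bar D)_v$.
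We need the pairing in two cases.

First, a divisor $D$ on a regular model of $X$ over $\Zz$, with a Green
function $g_\infty$ on $X(\Cc)$, defines an adelic divisor. For two of these
\begin{equation}
\label{eq:pairing}
\bar D\cdot\bar D'=\widehat{\deg}\big(\mathcal O(\bar D')|_D\big)
+\int_{X(\Cc)}g_\infty\,c_1(\bar D')_\infty .
\end{equation}
If $D$ and $D'$ have no common component, the first term equals
$\sum_\ell(D\cdot D')_\ell\log\ell+g'_\infty(D)$.
Secondly, if the divisor underlying $\bar D$ on $X$ is zero, then
$\bar D\cdot\bar D'=\sum_v\int g_v\,c_1(\bar D')_v$.

The next statement is due to Faltings \cite{Fa} and Hriljac \cite{Hr}. See
\cite{YZ} for adelic divisors.

\begin{theorem}
\label{th:hodge}
Let $\|\cdot\|^2$ be the N\'eron--Tate quadratic form on $J(\Qq)\otimes\Rr$
attached to twice the principal polarisation.
If $\deg D=0$ then $\bar D^2\le-\|D\|^2$. Equality holds if all the measures
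$c_1(\bar D)_v$ vanish.
\end{theorem}

We also recall Zhang's admissible metrics \cite{Z1}, see also
\cite[Appendix~A]{Yu}.

\begin{theorem}
\label{th:zhang}
Suppose that $g\ge1$. There exist probability measures $\mu_v$ such that:
\begin{enumerate}
\item $\mu_\infty=\frac{\sqrt{-1}}{2g}\sum_k\omega_k\wedge\bar\omega_k$ for
an orthonormal basis of holomorphic differentials. The measure $\mu_\ell$ is
supported on the minimal skeleton, so it gives no mass to an open disc.
\item Each $\xi\in X(\Qq)$ extends to an adelic divisor $\bar A$ with
$c_1(\bar A)_v=\mu_v$, whose Green functions have integral zero against
$\mu_v$. It satisfies $\bar A^2\le0$.
\end{enumerate}
\end{theorem}

The last inequality comes from the adjunction formula
$\bar A^2=-\omega_a\cdot\bar A$. The admissible canonical class $\omega_a$
is trivial for $g=1$ and nef for $g\ge2$.

\subsection{Divisors attached to integral points}
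\label{ssec:divisors}

Here $g$ is arbitrary. Let $\YY\subset\Pp^2_\Zz$ be the closure of $\CC$.
Let $\XX$ be the minimal desingularisation of the normalisation of $\YY$,
and let $\pi:\XX\to\YY$ be the natural map. We refer to
\cite[Chapters 8 and 9]{Li} for arithmetic surfaces.
Let $K$ be the relative canonical class of $\XX$. By minimality, $K$ has
non-negative degree on every curve contracted by $\pi$.

Let $L$ be the pull-back to $\XX$ of the line at infinity. We define
$\bar L$ by the Green function
$$\log\max\Big(1,\frac{|x|}{B+1},\frac{|y|}{B+1}\Big).$$

Let $\xi_i=(x_i,y_i)$, $1\le i\le n$, be distinct ordinary points, and let
$E_i\subset\XX$ be the corresponding sections. We write $i\sim_\ell j$ if
$E_i$ and $E_j$ pass through the same point of the fiber at $\ell$.

Set $\rho=1/(4M^2)$. For $|s|\le\rho$ and $|t|=1/(2M)$ we have
$$\big|P(x_i+s,y_i+t)-P_y(\xi_i)\,t\big|\le\frac1{4M}<|P_y(\xi_i)\,t|.$$
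By Rouch\'e's theorem there is a closed disc $\Delta_i\subset X(\Cc)$ with
centre $\xi_i$, coordinate $s=x-x_i$ and radius $\rho$, on which
$|x|,|y|\le B+1$.
We define $\bar E_i$ by the Green function equal to $\log(\rho/|s|)$ on
$\Delta_i$ and to $0$ elsewhere. (Green functions of this kind are used in
\cite{Bs}.) Its curvature is the uniform probability measure on the
circle $\partial\Delta_i$.

\begin{lemma}
\label{lem:inter}
We have:
\begin{enumerate}
\item \label{it:i1} $\bar L^2\ge-d^2\beta$;
\item \label{it:i2} $\bar L\cdot\bar E_i=0$;
\item \label{it:i3} $\bar E_i\cdot\bar E_j\ge\sum_{\ell\,:\,i\sim_\ell j}\log\ell$ for $i\ne j$;
\item \label{it:i4} $\bar E_i^2\ge-\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(\ref{it:i1}) Let $\bar L'$ be $L$ with the Green function
$\log\max(B+1,|x|,|y|)$. Then $\bar L'^2=\bar L^2+2d\log(B+1)$.
We compute $\bar L'^2$ by \eqref{eq:pairing}. The first term is
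non-negative, because $L$ is effective and heights for $\bar L'$ are at
least the naive heights. The second is at least $d\log(B+1)$, because the
curvature is a positive measure of mass $d$. So $\bar L^2\ge-d\log(B+1)$.

(\ref{it:i2}) As $\xi_i$ is integral, $E_i$ does not meet $L$. The Green
function of $\bar E_i$ vanishes at the points at infinity, and that of
$\bar L$ vanishes on $\partial\Delta_i$.

(\ref{it:i3}) The Green functions and the curvatures are non-negative, so
the archimedean terms of \eqref{eq:pairing} are non-negative.

(\ref{it:i4}) The integral in \eqref{eq:pairing} vanishes. So $-\bar E_i^2$
is the arithmetic degree of the conormal bundle $\omega_{\XX/\Zz}|_{E_i}$,
for the metric in which $dx$ has norm $\rho$.

Write $\omega_{\XX/\Zz}=\pi^*\omega_{\YY/\Zz}(-Z)$. The image of $Z$ on the
normalisation of $\YY$ is the conductor, which is effective. Moreover $Z$
has non-positive degree on every contracted curve. The intersection form on
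these curves is negative definite, so $Z$ is effective. It does not contain
$E_i$, as $\xi_i$ is a smooth point of $\CC$.

On the affine part of $\YY$ the sheaf $\omega_{\YY/\Zz}$ is generated by
$dx/P_y$. Hence the section $dx$ of $\omega_{\XX/\Zz}|_{E_i}$ has order
$v_\ell(P_y(\xi_i))-(Z\cdot E_i)_\ell$ at $\ell$. We get
$$-\bar E_i^2\le\log|P_y(\xi_i)|-\log\rho\le\Lambda.\qedhere$$
\end{proof}

\subsection{A weighted larger sieve}

The divisors $\bar D_i=\bar E_i-\frac1d\bar L$ have degree zero on $X$.
We say that a family of vectors $a_1,\ldots,a_n$ in a Euclidean space is
\defi{subordinate} if
$$\Big\|\sum_i z_ia_i\Big\|^2\le-\Big(\sum_iz_i\bar D_i\Big)^2
\qquad\text{for all }z\in\Rr^n.$$
By Theorem \ref{th:hodge}, the classes of the $D_i$ in $J(\Qq)\otimes\Rr$
form a subordinate family, and so do the zero vectors.

We denote by $\Ee$ the average over all indices $i$, or over all $n^2$
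pairs $(i,j)$. A \defi{weight} is a symmetric positive semi-definite matrix
$w=(w_{ij})$ with non-negative entries and $\Ee(w_{ij})=1$.
We write $|w|$ for its largest entry.

\begin{lemma}
\label{lem:sieve}
Let $(a_i)$ be subordinate. Then $\|a_i\|^2\le\beta+\Lambda$. For every
weight $w$ and every finite set $\Pi$ of primes,
$$\Ee\big(w_{ij}\langle a_i,a_j\rangle\big)
+\sum_{\ell\in\Pi}\Ee\big(w_{ij}1_{i\sim_\ell j}\big)\log\ell
\ \le\ \beta+\frac{|w|}{n}\Big(\Lambda+\sum_{\ell\in\Pi}\log\ell\Big).$$
\end{lemma}

\begin{proof}
By Lemma \ref{lem:inter}, for all $i,j$,
$$-\bar D_i\cdot\bar D_j\le\beta-\bar E_i\cdot\bar E_j
\le\beta-\sum_{\ell\in\Pi}1_{i\sim_\ell j}\log\ell
+1_{i=j}\Big(\Lambda+\sum_{\ell\in\Pi}\log\ell\Big).$$
The case $i=j$ gives the first assertion.
The matrix with entries $-\bar D_i\cdot\bar D_j-\langle a_i,a_j\rangle$ is
positive semi-definite, so its scalar product with $w$ is non-negative.
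This gives the second.
\end{proof}

In a space of small dimension there are weights that make the first term
large. The lower bound for moments in the next proof is the inequality of
Sidelnikov \cite{Si}.

\begin{lemma}
\label{lem:weight}
Let $a_1,\ldots,a_n\in\Rr^r$ satisfy $\|a_i\|^2\le R$ and $\Ee\|a_i\|^2\ge h>0$.
Let $k$ be an integer with $1\le k\le r$, and let $0<u\le\frac h6\sqrt{k/r}$.
Then there is a weight $w$ such that
$$\Ee\big(w_{ij}\langle a_i,a_j\rangle\big)\ge u
\quad\text{ and }\quad |w|\le(R/u)^{2k}.$$
\end{lemma}

\begin{proof}
Put $t_{ij}=\langle a_i,a_j\rangle$ and
$m_q=\Ee(t_{ij}^q)=\|\Ee(a_i^{\otimes q})\|^2\ge0$.
Let $G$ be the expectation of $\gamma^{\otimes2k}$, where $\gamma$ is a
standard Gaussian vector in $\Rr^r$. Then
\begin{gather*}
\langle\Ee(a_i^{\otimes2k}),G\rangle=(2k-1)!!\ \Ee\|a_i\|^{2k}\ge(2k-1)!!\ h^k,\\
\|G\|^2=(2k-1)!!\ r(r+2)\cdots(r+2k-2)\le(2k-1)!!\ (3r)^k.
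\end{gather*}
Set $s=2u$. As $(2k-1)!!\ge(k/3)^k$, the Cauchy--Schwarz inequality gives
$$m_{2k}\ge\Big(\frac{kh^2}{9r}\Big)^k\ge s^{2k}.$$
By H\"older's inequality we deduce
$s^2m_{2k-2}\le s^2m_{2k}^{1-1/k}\le m_{2k}$.

Let $\phi(t)=t^{2k-2}(t+s)^2$. Its values are non-negative. Its
coefficients are non-negative too, so the matrix $(\phi(t_{ij}))$ is positive
semi-definite. Since $\phi(t)\le2t^{2k}+2s^2t^{2k-2}$, we have
$$m_{2k}\le\Ee\,\phi(t_{ij})\le4m_{2k},
\qquad \Ee\big(t_{ij}\phi(t_{ij})\big)\ge2s\,m_{2k}.$$
Take $w_{ij}=\phi(t_{ij})/\Ee\,\phi$. Then $\Ee(w_{ij}t_{ij})\ge s/2=u$.
As $|t_{ij}|$ and $s$ are at most $R$, we also have
$|w|\le4(R/s)^{2k}\le(R/u)^{2k}$.
\end{proof}

\subsection{Case of $\CC$ having positive genus}

We suppose that $g\ge1$, and we take for $a_i$ the class of $D_i$ in
$J(\Qq)\otimes\Rr$. To use Lemma~\ref{lem:weight} we need an upper bound for
the dimension and a lower bound for the norms. The first is standard,
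compare \cite{EV,OT}.

\begin{lemma}
\label{lem:rank}
The rank of $J(\Qq)$ is $O(\log B)$.
\end{lemma}

\begin{proof}
Consider the space of irreducible polynomials of degree $d$. Over the generic
point of a subvariety defined over $\Qq$, the normalisation of the
projective curve is smooth. It spreads out to a smooth projective family
over the locus where some integral polynomial in the coefficients is
invertible. By Noetherian induction finitely many such families suffice.
So $X$ has good reduction outside the divisors of a positive integer
$Q\ll H^{O(1)}\le B^{O(1)}$.

The field $\Qq(J[2])$ has bounded degree and is unramified outside $2Q$.
Hence its discriminant and its class number are at most $(2Q)^{O(1)}$, and
it has $O(\log2Q)$ primes dividing $2Q$. A $2$-descent over this field bounds
the rank by $O(\log 2Q)$.
\end{proof}

\begin{lemma}
\label{lem:norm}
We have $\Ee\|a_i\|^2\ge\Ee(\bar E_i\cdot\bar E_j)-1$.
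\end{lemma}

\begin{proof}
Let $\bar A_i$ be the extension of $\xi_i$ given by Theorem \ref{th:zhang},
and let $\bar F_i=\bar E_i-\bar A_i$. The divisor underlying $\bar F_i$ is
zero. If $g_{i,v}$ denotes the Green function of $\bar E_i$ at $v$, then for
every $j$
$$\bar F_i\cdot\bar A_j=\sum_v\int g_{i,v}\,d\mu_v .$$
The function $g_{i,\ell}$ vanishes outside the set of points with the same
reduction on $\XX$ as $\xi_i$. This set is an open disc, since $\XX$ is
smooth over $\Zz$ along $E_i$. So the finite places contribute zero.

On $\Delta_i$ the density of $\mu_\infty$ is a sum of squares of absolute
values of holomorphic functions. Its mean on the circle $|s|=t$ is therefore
a non-decreasing function of $t$. As $\mu_\infty(\Delta_i)\le1$, the
integral of $\log(\rho/|s|)$ is at most its value for the uniform
probability measure on $\Delta_i$, which is $\frac12$. Hence
$$\bar E_i\cdot\bar E_j\le\bar A_i\cdot\bar A_j+1+\bar F_i\cdot\bar F_j .$$
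By Theorem \ref{th:hodge} we have
$\Ee(\bar F_i\cdot\bar F_j)=(\Ee\,\bar F_i)^2\le0$. By its equality case,
$$2\bar A_i\cdot\bar A_j=\bar A_i^2+\bar A_j^2+\|a_i-a_j\|^2\le\|a_i-a_j\|^2.$$
We conclude with $\Ee\|a_i-a_j\|^2\le2\,\Ee\|a_i\|^2$.
\end{proof}

\begin{lemma}
\label{lem:genus}
There exists $\delta=\delta(d)>0$ such that $N(\CC,B)\ll B^{\frac1d-\delta}$
whenever $g\ge1$.
\end{lemma}

\begin{proof}
We may suppose that $B$ is large in terms of $d$.
By \eqref{eq:Lambda} and Lemma \ref{lem:rank} there is $C=C(d)\ge1$ such
that $\Lambda+2\beta\le C\beta$ and such that the rank of $J(\Qq)$ is at
most $r=\lceil C\beta\rceil$. Fix $\tau\in(0,\frac1{24}]$, depending only
on $d$, with
\begin{equation}
\label{eq:tau}
2C\,(24\tau)^2\log\frac{C}{2\tau}\le\frac\tau2 .
\end{equation}

\textbf{First step: choice of a residue class.}

Consider the primes between $e^{(1-\tau)\beta}$ and $2e^{(1-\tau)\beta}$.
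There are at least $4C$ of them. At an ordinary point we have
$1\le|P_y|\le e^{C\beta}$, so at most $2C$ of them divide $P_y$.
Hence for one of these primes $\ell$, at least half of the ordinary points
satisfy $\ell\nmid P_y$.

The polynomial $P$ has at most $d\ell$ zeros in $\Ff_\ell^2$. So we can
choose, among these points, $\xi_1,\ldots,\xi_n$ all congruent modulo $\ell$, with
\begin{equation}
\label{eq:class}
N(\CC,B)\le d^2+2d\ell n .
\end{equation}
At their common reduction $\YY$ is smooth over $\Zz$, so $\pi$ is an
isomorphism there. Thus $i\sim_\ell j$ for all $i,j$.

\textbf{Second step: the size of the class.}

We claim that $n\ll e^{\tau\beta/2}$. We may suppose that $n\ge4C$.
Note that $\Lambda+\log\ell\le C\beta$. By Lemmas \ref{lem:inter} and \ref{lem:norm},
$$\Ee\|a_i\|^2\ge\log\ell-\frac{C\beta}{n}-1\ge\frac\beta2 .$$
We apply Lemma \ref{lem:weight} with
$$R=C\beta,\qquad h=\frac\beta2,\qquad k=\lceil(24\tau)^2r\rceil,\qquad u=2\tau\beta.$$
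By \eqref{eq:tau} the weight satisfies $|w|\le(C/2\tau)^{2k}\ll e^{\tau\beta/2}$.
Lemma \ref{lem:sieve} with $\Pi=\{\ell\}$ gives
$$2\tau\beta+(1-\tau)\beta\le\beta+\frac{|w|}{n}\,C\beta .$$
So $n\le C|w|/\tau$, which proves the claim.

Now \eqref{eq:class} gives $N(\CC,B)\ll e^{(1-\tau/2)\beta}$, and we take
$\delta=\tau/(2d)$.
\end{proof}

Theorem \ref{th:inverse} follows from Lemma \ref{lem:rational} and
Lemma~\ref{lem:genus}. We choose its constant so that $c\ge d^2$.

\begin{proof}[Proof of Corollary \ref{cor:coord}]
By Theorem \ref{th:inverse} and Lemma \ref{lem:rational} the curve has a
birational parametrisation by polynomials over $\Qq$. As $\CC$ is
non-singular, this is a closed embedding of the affine line.
By the Abhyankar--Moh theorem \cite{AM}, which holds over any field of
characteristic zero, an automorphism over $\Qq$ sends the line $(x=0)$ to
$\CC$. It transforms $P$ into $\alpha x+k$ with $\alpha\in\Qq^*$, and an
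affine change of $x$ ends the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The sharp constant for polynomial curves}
\label{sec:poly}

Let $f\in\Zz[t]$ be monic of degree $d$. The function $b\mapsto\nu(f,b)$ is
multiplicative. For a prime power $\ell^k$, $k\ge0$, set
$$T=\{t\in\Zz_\ell\mid f(t)\in\ell^k\Zz_\ell\},$$
so that $\nu(f,\ell^k)=\ell^{k/d}\meas(T)$. The set $T$ is the disjoint
union of its maximal balls. We denote their number by $n(f,\ell^k)$.

\begin{lemma} \
\label{lem:local}
\begin{enumerate}
\item \label{it:k1} We have $n(f,\ell^k)\le d$.
\item \label{it:k2} Let $\ell>d$. If $n(f,\ell^k)\le1$ then $\nu(f,\ell^k)\le1$.
If $n(f,\ell^k)\ge2$ then $\nu(f,\ell^k)\le d\,\ell^{-1/d}$.
\item \label{it:k3} The maximum $\gamma_\ell=\max_{f,k}\nu(f,\ell^k)$ exists,
and equals $1$ for $\ell\ge d^d$. We have $\kappa_d=\prod_\ell\gamma_\ell$,
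and $\kappa_d=\nu(f,b)$ for some $f$ and $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
(\ref{it:k1}) Let $t\in T$, and let $\alpha$ be a root of $f$ nearest to $t$.
If $t'\in\Zz_\ell$ and $|t'-\alpha|\le|t-\alpha|$, then
$|t'-\alpha'|\le|t-\alpha'|$ for every root $\alpha'$, so $t'\in T$.
Hence two points of $T$ with a common nearest root lie in the same maximal ball.

(\ref{it:k2}) Let $a+\ell^j\Zz_\ell$ be a maximal ball, and let
$$F(t)=\ell^{-k}f(a+\ell^jt).$$
This polynomial maps $\Zz_\ell$ to itself, so it belongs to
$\frac1{d!}\Zz_\ell[t]$. Its leading coefficient is $F_d=\ell^{jd-k}$.
If $\ell>d$ we get $jd\ge k$, which gives the first bound.
If moreover $jd=k$, then $F$ is monic with integral coefficients. So
$F(t)\notin\Zz_\ell$ for $t\notin\Zz_\ell$, and there is no other ball.
When there are several balls, each therefore has measure at most
$\ell^{-(k+1)/d}$. This gives the second bound.

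(\ref{it:k3}) For $k=0$ we have $\nu=1$, so $\gamma_\ell=1$ for $\ell\ge d^d$
by (\ref{it:k2}). Now fix any $\ell$ and suppose that $\nu(f,\ell^k)\ge1$.
Define $F$ from a largest ball. By (\ref{it:k1}) we have $|F_d|\ge d^{-d}$,
so $F$ lies in a fixed compact set of polynomials of degree exactly $d$. Moreover
$$\nu(f,\ell^k)=|F_d|^{1/d}\meas\{t\in\Qq_\ell\mid F(t)\in\Zz_\ell\}$$
is a locally constant function of $F$. So $\nu(f,\ell^k)$ takes only
finitely many values that are at least $1$, and $\gamma_\ell$ exists.
The Chinese remainder theorem, applied to the coefficients of $f$, gives the
last assertion.
\end{proof}

At the real place we use a theorem of P\'olya \cite{Po}.

\begin{theorem}
\label{th:polya}
If $f\in\Rr[t]$ is monic of degree $d$ and $A>0$, then the set
$\{t\in\Rr\mid|f(t)|\le A\}$ has measure at most $4(A/2)^{1/d}$.
\end{theorem}

\begin{lemma}
\label{lem:upper}
For every polynomial curve $\CC$ of degree $d$ we have
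$$N(\CC,B)\le c_dB^{\frac1d}+O(1).$$
\end{lemma}

\begin{proof}
We may suppose that $N(\CC,B)>d^2$. Take the parametrisation of
Lemma~\ref{lem:rational}, with, say, $\deg p=d$.
Write $p(t)=(a_dt^d+\cdots+a_0)/b_0$ with integers $a_i$ and $b_0$.
After replacing $t$ by $t/a_d$ we have
$$p(t)=\pm\frac{f(t)}{b},$$
where $f\in\Zz[t]$ is monic and $b$ is an integer with $1\le b\le B^{O(1)}$.

An ordinary point comes from a parameter $t\in\Qq$ with $f(t)\in b\Zz$ and
$|f(t)|\le bB$. As $f$ is monic, $t$ is an integer.
The integers with $f(t)\in b\Zz$ form a disjoint union of
$m=\prod_{\ell^k\|b}n(f,\ell^k)$ arithmetic progressions, of total density
$\nu(f,b)\,b^{-1/d}$. The real set $(|f|\le bB)$ is a union of at most $d$
intervals. By Theorem~\ref{th:polya},
\begin{equation}
\label{eq:count}
N(\CC,B)\le2^{2-\frac1d}\,\nu(f,b)\,B^{\frac1d}+dm+d^2 .
\end{equation}

\textbf{First case: $n(f,\ell^k)\le1$ for all $\ell^k\|b$ with $\ell\ge(2d)^d$.}

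Then $m=O(1)$ by Lemma \ref{lem:local}, and we conclude with $\nu(f,b)\le\kappa_d$.

\textbf{Second case: $n(f,\ell^k)\ge2$ for some $\ell^k\|b$ with $\ell\ge(2d)^d$.}

Then $\nu(f,\ell^k)\le\frac12$, so $\nu(f,b)\le\frac12\kappa_d$.
The number $b$ has $O(\log B/\log\log 3B)$ prime factors, so $m\ll B^{1/(2d)}$.
By \eqref{eq:count},
$$N(\CC,B)\le\tfrac12c_dB^{\frac1d}+O\big(B^{\frac1{2d}}\big)\le c_dB^{\frac1d}+O(1).\qedhere$$
\end{proof}

\begin{lemma}
\label{lem:lower}
For each $B\ge2$ there is a polynomial curve $\CC$ of degree $d$ with
$N(\CC,B)\ge c_dB^{\frac1d}-O(1)$.
\end{lemma}

\begin{proof}
Fix $f_0$ and $b$, depending only on $d$, with $\nu(f_0,b)=\kappa_d$. Set
$$R=2(bB/2)^{1/d},\qquad S=R-2^{d-1}db .$$
We may suppose that $B$ is so large that $1\le S\le B$.
Let $T_d$ be the Chebyshev polynomial. The polynomial $2(S/2)^d\,T_d(t/S)$
is monic, and it is bounded by $2(S/2)^d$ on $[-S,S]$.
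We move each of its $d$ lower coefficients by at most $b$, to get a monic
$f\in\Zz[t]$ with $f\equiv f_0\pmod b$. On $[-S,S]$ we have
$$|f(t)|\le2^{1-d}S^d+dbR^{d-1}=2^{1-d}\big(S^d+(R-S)R^{d-1}\big)\le2^{1-d}R^d=bB.$$
Let $\CC=(by=f(x))$. Each integer $x\in[-S,S]$ with $f(x)\equiv0\pmod b$
gives an integral point in the square. So
$$N(\CC,B)\ge2S\,\kappa_d\,b^{-1/d}-b=c_dB^{\frac1d}-O(1).\qedhere$$
\end{proof}

By Theorem \ref{th:inverse} the bound of Lemma \ref{lem:upper} also holds
for the curves that are not polynomial. With Lemma \ref{lem:lower} this
proves Theorem~\ref{th:sharp}.

\begin{example}
\label{ex:conic}
Let $d=2$. By Lemma \ref{lem:local} we have $\gamma_\ell=1$ for $\ell\ge5$
and $\gamma_3\le2/\sqrt3$.
For $\ell=2$, a maximal ball contributes $|F_2|^{1/2}$ to $\nu$, where
$|F_2|\le2$. If $|F_2|\ge1$ then $F/F_2$ has integral coefficients and the
ball is the only one. So $\gamma_2\le\sqrt2$.
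The congruence $t^2\equiv1\pmod{24}$ has $8$ solutions and reaches these
bounds. Hence $\kappa_2=\sqrt{8/3}$, and every irreducible conic satisfies
$$N(\CC,B)\le\frac8{\sqrt3}\sqrt B+O(1)$$
with an absolute implied constant. For integral $B$ there is equality for
the parabola $24(y+B)=x^2-1$.
\end{example}

\begin{example}
\label{ex:binom}
Every value of $f(t)=t(t-1)\cdots(t-d+1)$ at an integer is divisible by
$d!$. So $\kappa_d\ge\nu(f,d!)=(d!)^{1/d}\ge d/e$.
\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Dependence on the degree}
\label{sec:degree}

We return to the notation of Section \ref{sec:inverse}, for a curve of any
genus. Now $\xi_1,\ldots,\xi_n$ are all the ordinary points, and implied
constants no longer depend on $d$.

For each prime $\ell$, choose a component $G_\ell$ of the fiber $\XX_\ell$
that meets the largest number of sections $E_i$. Let $\theta_\ell$ be the
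proportion of the sections that do not meet $G_\ell$, and let
$$\Theta(Y)=\sum_{\ell\le Y}\theta_\ell .$$
Almost all fibers are irreducible, so $\Theta$ is bounded.
A prime with $\theta_\ell>0$ contributes less to the sieve. The next lemma
will let us recover this loss from the weight.

\begin{lemma} \
\label{lem:vertical}
\begin{enumerate}
\item \label{it:v1} For every weight $w$ and every $\ell$,
$$\Ee\big(w_{ij}1_{i\sim_\ell j}\big)\ge\frac{1-2|w|\theta_\ell}{\ell+1+d^2\sqrt\ell}.$$
\item \label{it:v2} For every $Y\ge2$ there is a subordinate family in
$\Rr^r$, for some $r\le Y$, with $\|a_i\|^2\le Y$ and
$\Ee\|a_i\|^2\ge\Theta(Y)/(7d^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We count intersection numbers with divisors in $\XX_\ell$ over $\Ff_\ell$.
First, $(K+2L)\cdot G\ge0$ for every component $G$ of $\XX_\ell$.
This is clear if $\pi$ contracts $G$. Otherwise $L\cdot G$ is a positive
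multiple of $h^0(\mathcal O_G)$, while
$K\cdot G=-G^2-2\chi(\mathcal O_G)\ge-2h^0(\mathcal O_G)$.

Let $Z$ be a reduced connected union of components that contains $G_\ell$.
It has a rational point, so $h^0(\mathcal O_Z)=1$. By adjunction
\begin{equation}
\label{eq:adj}
2h^1(\mathcal O_Z)-Z^2=K\cdot Z+2\le(K+2L)\cdot\XX_\ell+2=2g+2d\le d^2 .
\end{equation}
Both $2h^1(\mathcal O_Z)$ and $-Z^2$ are non-negative, so both are at most $d^2$.

(\ref{it:v1}) Each section meets $\XX_\ell$ at one smooth rational point.
In particular $G_\ell$ is geometrically irreducible. By \eqref{eq:adj} and
Weil's bound it has at most $q=\ell+1+d^2\sqrt\ell$ smooth rational points.
So the set $I$ of indices of the sections that meet $G_\ell$ splits into at
most $q$ classes for $\sim_\ell$.
Write $w_{ij}=\langle v_i,v_j\rangle$. The Cauchy--Schwarz inequality,
applied to the sums of the $v_i$ over these classes, gives
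$$\sum_{i\sim_\ell j}w_{ij}\ge\frac1q\sum_{i,j\in I}w_{ij}
\ge\frac{n^2(1-2|w|\theta_\ell)}{q}.$$

(\ref{it:v2}) We choose for each $\ell$ a divisor $Z_\ell$ as above, and we
denote by $\sigma_\ell$ the proportion of the sections that meet it.
If $\theta_\ell\le\frac23$ we take $Z_\ell=G_\ell$.
Otherwise each component meets less than a third of the sections. The fiber
is connected, so we can add components one at a time, keeping the union
connected, until $\frac13\le\sigma_\ell\le\frac23$.
In both cases the numbers $E_i\cdot Z_\ell\in\{0,1\}$ have variance
$\sigma_\ell(1-\sigma_\ell)\ge\frac29\theta_\ell$. Set
$$a_i=\Big(\frac{\sqrt{\log\ell}}{d}\ D_i\cdot Z_\ell\Big)_{\ell\le Y}.$$
We have $D_i\cdot Z_\ell=E_i\cdot Z_\ell-\frac1dL\cdot Z_\ell\in[-1,1]$.
The two bounds for the norms follow, since $\sum_{\ell\le Y}\log\ell\le2Y$
and $\frac29\log2\ge\frac17$.

It remains to see that the family is subordinate. Let
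$\bar D=\sum z_i\bar D_i$ and $t_\ell=(D\cdot Z_\ell)/d^2$.
By Theorem \ref{th:hodge} and \eqref{eq:adj},
\begin{align*}
0\ge\Big(\bar D+\sum_{\ell\le Y}t_\ell Z_\ell\Big)^2
&\ge\bar D^2+\sum_{\ell\le Y}\big(2t_\ell\,D\cdot Z_\ell-d^2t_\ell^2\big)\log\ell\\
&=\bar D^2+\Big\|\sum_iz_ia_i\Big\|^2 .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:degree}]
Fix $\eta\in(0,\frac18)$ with $4/(1-4\eta)\le4+\epsilon$. Implied constants
depend only on $\eta$. Let $Y_0=d^{4/(1-4\eta)}$. Let $Y$ be the smallest
real number, at least $Y_0$, such that
$$\Theta(t)\le t^{1-\eta}\quad\text{ for all }t\ge Y.$$
Then either $Y=Y_0$ or $\Theta(Y)\ge Y^{1-\eta}$.

Let $Y\le Y_1\le Y_2$, and let $\Pi$ be the set of primes in $(Y_1,Y_2]$.
Summing over dyadic intervals we get
$\sum_{\ell>Y_1}\theta_\ell(\log\ell)/\ell\ll Y_1^{-\eta/2}$.
As $Y_1\ge d^4$ we also have $\sum_{\ell>Y_1}d^2\ell^{-3/2}\log\ell\ll1$.
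So Lemma~\ref{lem:vertical} and Mertens' estimate give
$$\sum_{\ell\in\Pi}\Ee\big(w_{ij}1_{i\sim_\ell j}\big)\log\ell
\ge\log\frac{Y_2}{Y_1}-O\big(1+|w|Y_1^{-\eta/2}\big).$$
Suppose that $|w|\ll Y_1^{\eta/2}$, and that
$\Ee(w_{ij}\langle a_i,a_j\rangle)\ge u$ for some subordinate family.
Take $Y_2=Y_1\max(1,Ce^{\beta-u})$ with $C=C(\eta)$ large. The left side in
Lemma~\ref{lem:sieve} is then at least $\beta+1$, so
\begin{equation}
\label{eq:n}
n\ll|w|\big(\Lambda+Y_1+Y_1e^{\beta-u}\big).
\end{equation}

\textbf{First case: $Y=Y_0$.}

We take $a_i=0$, $w_{ij}=1$, $u=0$ and $Y_1=Y_0$. Then \eqref{eq:n} gives
$n\ll\Lambda+Y_0e^\beta$.

\textbf{Second case: $\Theta(Y)\ge Y^{1-\eta}$.}

We take the family of Lemma \ref{lem:vertical}. We apply
Lemma~\ref{lem:weight} with
$$R=Y,\qquad h=\frac{Y^{1-\eta}}{7d^2},\qquad k=1,\qquad u=\frac{Y^\eta}{42}.$$
This value of $u$ is allowed because $r\le Y$ and $Y^{1/2-2\eta}\ge d^2$.
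The weight satisfies $|w|\ll Y^2$, so we can take $Y_1=Y^{4/\eta}$.
As $Y^{2+4/\eta}e^{-u}\ll1$, the bound \eqref{eq:n} gives
$$n\ll Y^2\Lambda+Y^{2+4/\eta}+e^\beta .$$
Moreover $h\le\beta+\Lambda$ by Lemma \ref{lem:sieve}. By
\eqref{eq:Lambda} this implies $Y\ll(d^6\log B)^2$.

\textbf{End of the proof.}

In both cases there is an exponent $A=A(\eta)$ such that
$$N(\CC,B)\ll(d\log B)^A+d^{4+\epsilon}B^{\frac1d}.$$
Put $\lambda=\frac1d\log B$. If $\lambda\ge4A\log d$, then
$$(d\log B)^A=(d^2\lambda)^A\le e^{\lambda/2}\lambda^A\ll B^{\frac1d}.$$
If $\lambda<4A\log d$, the theorem of \cite{CCDN} quoted in the introduction
gives $N(\CC,B)\ll d^4(\log d)B^{\frac1d}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
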